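\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\qn}{\mathsf{qn}}
\newcommand{\sn}{\mathsf{sn}}
\newcommand{\tn}{\mathsf{tn}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\Oh}{\mathcal{O}}

\title{Queue-Number is Exponential in Tree-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{queue-number} of a graph is the least $q$ for which the vertices can be ordered, and the edges $q$-coloured, so that nested edges receive different colours. Dujmovi\'c, Morin and Wood (2005) proved that queue-number and the related \emph{track-number} are bounded by tree-width, and asked whether the bound on queue-number can be made polynomial. We prove three results.

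(1) The maximum queue-number of a graph with tree-width $k$ is $2^{\Theta(k)}$. Thus the upper bound $2^k-1$ of Wiechert (2017) is optimal up to a constant factor in the exponent. The best previous lower bound was $k+1$.

(2) Graphs with $3$-stack layouts have unbounded queue-number. Hence queue-number is not bounded by stack-number, which settles a problem of Heath, Leighton and Rosenberg (1992).

(3) The maximum track-number of a graph with tree-width $k$ is at least $2^{\Omega(k)}$ and at most $2^{k^2/2+\Oh(k\log k)}$. The best previous bounds were $\Omega(k^2)$ and $2^{k^2+\Oh(k)}$.

The lower bounds come from an entropy analysis of a knockout tournament whose results are announced late.
\end{abstract}

\section{Introduction}

In a \emph{queue layout}, the vertices of a graph are placed along a line and the edges are divided into classes, called \emph{queues}, none of which contains two nested edges. Forbidding crossings instead of nestings gives a \emph{stack layout}. The least possible numbers of classes are the \emph{queue-number} and the \emph{stack-number} of the graph. Heath, Leighton and Rosenberg~\cite{HLR,HR} used these parameters to compare the power of the two data structures.

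Dujmovi\'c, Morin and Wood~\cite{DMW} proved that graphs of bounded tree-width have bounded queue-number. This theorem later became an ingredient in the proof that planar graphs have bounded queue-number~\cite{Planar}. Their bound is doubly exponential in the tree-width $k$, and they asked whether a polynomial bound holds, or at least a singly exponential one. Wiechert~\cite{Wiechert} obtained the upper bound $2^k-1$ and the lower bound $k+1$. To our knowledge, neither has since been improved for general $k$.

Our first result determines the true order of growth in the theorem of Dujmovi\'c, Morin and Wood. We construct graphs with tree-width at most $k$ and queue-number at least $2^{k/98-2}$ (Theorem~\ref{thm:main}). So the optimal bound is $2^{\Theta(k)}$, and no polynomial bound exists.

Our second result concerns the comparison of stacks and queues. Dujmovi\'c \emph{et al.}~\cite{DEHMW} showed that stack-number is not bounded by queue-number, and left open the reverse direction. Combining our lower bound with a reduction of Dujmovi\'c and Wood~\cite{DW}, we show that queue-number is not bounded by stack-number (Theorem~\ref{thm:stack}).

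Our third result is about track layouts, the structures through which the theorem in \cite{DMW} was proved and applied to three-dimensional drawing. For tree-width $k$, we raise the lower bound on the number of tracks from quadratic to exponential, and reduce the best upper bound to roughly its square root (Theorem~\ref{thm:track}).

The main construction encodes a knockout tournament, in which the result of each match is withheld until several later groups of players have entered. Few players are in contention at any moment, so the tree-width is proportional to the number of rounds. From a $q$-queue layout we derive a cost for the winner of each match, defined in terms of entropy. The winners of the last round have cost $\Oh(\log q)$. The delay forces the average cost to rise by a constant in every round, and so $q$ is exponential in the number of rounds.

Precise statements and earlier bounds are given in \S\ref{sec:background}. The two tools for the lower bound, a Ramsey argument and an entropy inequality, are developed in \S\ref{sec:replication} and \S\ref{sec:entropy}. The graphs are constructed in \S\ref{sec:tournament} and analysed in \S\ref{sec:lower}. Stack layouts are treated in \S\ref{sec:subdivisions} and track layouts in \S\ref{sec:tracks}. Some remaining questions are listed in \S\ref{sec:open}.

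\section{Background and Results}\label{sec:background}

Graphs are finite and simple, and logarithms are binary. We write $[u,v]$ for $\{u,u+1,\dots,v\}$ and $[n]$ for $[1,n]$. A parameter $\alpha$ is \emph{bounded by} a parameter $\beta$ if some function $f$ satisfies $\alpha(G)\le f(\beta(G))$ for all graphs $G$.

\subsection{Tree-Width}

A \emph{tree-decomposition} of $G$ assigns a \emph{bag} of vertices of $G$ to each node of a tree, so that each edge lies in some bag, and the nodes whose bags contain a given vertex form a non-empty subtree. The \emph{tree-width} $\tw(G)$ is the least $k$ for which $G$ has a tree-decomposition with bags of size at most $k+1$. As in \cite{DMW}, a \emph{$k$-tree} is a graph with a \emph{construction order} of its vertices, in which the earlier neighbours of each vertex form a clique of size at most $k$. For $k\ge1$, every graph with tree-width at most $k$ is a subgraph of a connected $k$-tree.

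\subsection{Queue Layouts}

Given a vertex-ordering $<$, two edges $vw$ and $xy$ are \emph{nested} if $v<x<y<w$. A \emph{$q$-queue layout} is a vertex-ordering together with a partition of the edges into $q$ sets, each free of nested pairs. We write $\qn(G)$ for the queue-number. For $\tw(G)\le k$, Dujmovi\'c \emph{et al.}~\cite{DMW} proved that $\qn(G)<3^k\cdot6^{(4^k-3k-1)/9}$, and Wiechert~\cite{Wiechert} proved that $\qn(G)\le2^k-1$. Wiechert also found $k$-trees with queue-number at least $k+1$, for all $k\ge2$. The following theorem is proved in \S\ref{sec:lower}. We have not optimised its constants.

\begin{theorem}\label{thm:main}
For every integer $k\ge1$ there is a bipartite graph $G$ with $\tw(G)\le k$ and
\[\qn(G)\;\ge\;2^{k/98-2}.\]
\end{theorem}

Together with Wiechert's upper bound, this gives our first result.

\begin{corollary}
The maximum queue-number of a graph with tree-width at most $k$ is $2^{\Theta(k)}$.\qed
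\end{corollary}

\subsection{Stack Layouts and Polynomial Expansion}

Two edges $vw$ and $xy$ \emph{cross} if $v<x<w<y$. An \emph{$s$-stack layout} is a vertex-ordering together with a partition of the edges into $s$ sets, each free of crossing pairs. We write $\sn(G)$ for the stack-number. Graphs with $2$-stack layouts are planar, and therefore have bounded queue-number~\cite{Planar}. Dujmovi\'c and Wood~\cite{DW} showed that if $3$-stack graphs had bounded queue-number, then queue-number would be bounded by a polynomial in stack-number. In \S\ref{sec:subdivisions} we apply their argument to Theorem~\ref{thm:main}, with the following outcome.

\begin{theorem}\label{thm:stack}
For all large $k$ there is a graph with stack-number at most $3$, tree-width at most $k$, and queue-number $2^{\Omega(k/\log k)}$. In particular, queue-number is not bounded by stack-number.
\end{theorem}

An \emph{$r$-shallow minor} of a graph is obtained from a subgraph by contracting disjoint connected subgraphs of radius at most $r$. A class has \emph{polynomial expansion} if the average degree of the $r$-shallow minors of its members is bounded by a polynomial in $r$. Whether such classes have bounded queue-number is posed as an open problem in \cite{DEHMW}. This is also answered in \S\ref{sec:subdivisions}.

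\begin{theorem}\label{thm:expansion}
Some class of graphs has polynomial expansion and unbounded queue-number.
\end{theorem}

\subsection{Track Layouts and Three-Dimensional Drawings}

A \emph{track layout} partitions the vertices into ordered independent sets, called \emph{tracks}, with no \emph{X-crossing}. That is, there are no edges $xy$ and $x'y'$ with $x'<x$ in one track and $y<y'$ in another. The least possible number of tracks is the \emph{track-number} $\tn(G)$. For tree-width $k$, a quadratic lower bound is proved in \cite{DMW}, and the upper bound $(k+1)(2^{k+1}-2)^k$ is proved in \cite{Wiechert}. Pupyrev~\cite{Pupyrev} asked for a better upper bound. The recent table of Bekos \emph{et al.}~\cite{BDHK} still lists a quadratic lower bound and Wiechert's upper bound. We improve both.

\begin{theorem}\label{thm:track}
For $k\ge1$, the maximum track-number $t_k$ of a graph with tree-width at most $k$ satisfies
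\[2^{k/98-2}\;<\;t_k\;\le\;3^k(k+1)^{2k+2}\,2^{k(k+5)/2}.\]
\end{theorem}

\begin{proof}
Every graph satisfies $\qn(G)\le\tn(G)-1$ \cite{DMW}, so the lower bound follows from Theorem~\ref{thm:main}. The upper bound is Lemma~\ref{lem:tracks}.
\end{proof}

A graph with a crossing-free straight-line drawing on the $A\times B\times C$ grid has track-number at most $2AB$ \cite{DMW}. Graphs of bounded tree-width have $\Oh(1)\times\Oh(1)\times\Oh(n)$ drawings \cite{DMW}, and we conclude that the cross-section of such drawings must grow exponentially.

\begin{corollary}
For every $k\ge1$ there is a graph with tree-width at most $k$ all of whose $A\times B\times C$ drawings satisfy $AB>2^{k/98-3}$.\qed
\end{corollary}

\section{Queue Layouts of Replicated Graphs}\label{sec:replication}

Let $T$ be a rooted tree whose root has depth $1$. Let $D(p)$ be the set of descendants of a node $p$, including $p$. A graph $G$ with vertex set $V(T)$ is a graph \emph{over} $T$ if every edge joins a node to one of its descendants. When we write an edge as $xy$, the ancestor is $x$. We call $x$ the \emph{upper} end and $y$ the \emph{lower} end. The \emph{width} of $G$ over $T$ is the maximum, over all nodes $v$, of the number of proper ancestors of $v$ with a neighbour in $D(v)$.

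The \emph{replication} $G^{(N)}$ is obtained by making $N$ copies of everything below each node. Formally, its vertices are the pairs $(v,a)$, where $v\in V(T)$ and $a$ is a word over $[N]$ of length $\operatorname{depth}(v)-1$. We call $(v,a)$ a \emph{copy} of $v$. For each edge $xy$ of $G$, the copies $(x,a)$ and $(y,b)$ are adjacent whenever $a$ is a prefix of $b$.

\begin{lemma}\label{lem:width}
If $G$ has width at most $k$ over $T$, then $\tw(G^{(N)})\le k$ for all $N$.
\end{lemma}

\begin{proof}
The copies form a rooted tree, in which $(u,a)$ is an ancestor of $(v,b)$ if $u$ is an ancestor of $v$ and $a$ is a prefix of $b$. Let the bag of $(v,b)$ consist of $(v,b)$ and those proper ancestors $(u,a)$ for which $u$ has a neighbour in $D(v)$. Each bag has size at most $k+1$, and each edge lies in the bag of its lower end. If $(u,a)$ is in the bag of $(v,b)$, then it is in every bag on the path between them. So this is a tree-decomposition.
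\end{proof}

The next lemma contains everything that the proof of Theorem~\ref{thm:main} uses about queue layouts. Passing to copies that are laid out uniformly is a familiar step in lower bounds for linear layouts; see \cite{DEHMW}, for example. Here it is done at all depths at once.

\begin{lemma}\label{lem:classes}
For every graph $G$ over $T$ and every $q\ge1$, there is an integer $N$ with the following property. If $\qn(G^{(N)})\le q$, then there is a colouring of $E(G)$ with $2q$ colours, and an equivalence relation $\sim_p$ on $D(p)$ for each node $p$, such that:
\begin{enumerate}
\item[\textup{(a)}] $\{p\}$ is a class of $\sim_p$;
\item[\textup{(b)}] if $p'$ is a child of $p$ and $u\sim_{p'}v$, then $u\sim_pv$;
\item[\textup{(c)}] if $xy$ and $x'y'$ are edges of the same colour with $x,x'\in D(p)$, then $y\sim_py'$ implies $x\sim_px'$, and the converse holds when $x\ne p$.
\end{enumerate}
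\end{lemma}

\begin{proof}
Take a $q$-queue layout of $G^{(N)}$. Colour each edge by its queue and by whether its upper end precedes its lower end. Two edges of the same colour cannot have their upper ends in one strict order and their lower ends in the opposite strict order, since they would be nested. We refer to this as \emph{monotonicity}.

Let $d$ be the maximum depth in $T$. Each $2d$-element subset of $[N]$, identified with $[2d]$ in increasing order, induces a vertex-ordering and an edge-colouring of $G^{(2d)}$. The number of possibilities does not depend on $N$. By Ramsey's theorem, if $N$ is large then there is a set $M\subseteq[N]$ of size $3^d+2d$ all of whose $2d$-element subsets induce the same ordering and colouring. Discard the largest $2d$ elements of $M$; they serve to pad smaller subsets. Now consider copies $(u,a)$ and $(v,b)$ whose letters are in $M$. Their relative order, and the colour of any edge between them, depend only on $u$, $v$ and the pattern of equalities and inequalities among the letters of $ab$.

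Order the non-empty words over $[3]$ of length less than $d$ lexicographically, with each word preceding its extensions. Let $f$ be a strictly increasing map from these words to $M$. Embed $G^{(3)}$ in $G^{(N)}$ by
\[(v,\;a_1a_2\cdots a_r)\;\mapsto\;\bigl(v,\;f(a_1)\,f(a_1a_2)\cdots f(a_1a_2\cdots a_r)\bigr),\]
and work in $G^{(3)}$ from now on. Every image word is increasing. Hence all copies of an edge of $G$ have the same colour, which we assign to that edge.

Suppose that words $a$ and $b$ first differ in position $t$, with $a_t<b_t$. Their images agree before position $t$, and every letter of the image of $a$ is smaller than the $t$th letter of the image of $b$. So the pattern is determined by $t$ and the two lengths. Fix a copy $(p,a)$ of a node $p$. For a proper descendant $u$ of $p$ and $i\in[3]$, let $u^i$ denote any copy of $u$ whose word begins with $ai$. We have shown the following, regardless of which copies are chosen:
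\begin{equation}\label{eq:uniform}
\text{for $i\ne j$, the order of $u^i$ and $v^j$ depends only on $p$, $u$, $v$ and whether $i<j$.}
\end{equation}

Make $\{p\}$ a class of $\sim_p$, so that (a) holds. For proper descendants $u$ and $v$ of $p$, put $u\sim_pv$ if $v^2$ lies between $u^1$ and $u^3$. By \eqref{eq:uniform}, this happens in one of two ways. Either $u^i<v^j$ and $v^i<u^j$ for all $i<j$, and we call the pair $(u,v)$ \emph{rising}, or all these inequalities are reversed, and we call it \emph{falling}. Thus $\sim_p$ is symmetric, and it is reflexive by \eqref{eq:uniform}. If $(u,v)$ is rising then $v^1<u^2<v^3$, so $(v,v)$ is rising; likewise for falling. Hence if $u\sim_pv\sim_pw$, then both pairs are of the same kind, say rising. Then $u^1<v^2<w^3$ and $w^1<v^2<u^3$, so $u\sim_pw$. Therefore $\sim_p$ is an equivalence relation.

For (b), we may assume that $u\ne v$, so both are proper descendants of $p'$. Below the copy $(p',a2)$, some copy of $v$ lies between two copies of $u$. Since $u\sim_pu$, these two copies lie between $u^1$ and $u^3$. So does the copy of $v$, and thus $u\sim_pv$.

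For (c), choose copies $y^1$, $(y')^2$ and $y^3$. Let $\xi_1$, $\xi_2$ and $\xi_3$ be the copies of $x$, $x'$ and $x$ adjacent to them, respectively. Suppose that $y\sim_py'$. By monotonicity, $\xi_2$ lies weakly between $\xi_1$ and $\xi_3$. If $x=p$ then $\xi_1=\xi_3$, which forces $x'=p$. By symmetry, $x'=p$ forces $x=p$. If neither is $p$, then $\xi_1,\xi_2,\xi_3$ are distinct, and $x\sim_px'$ by definition. Conversely, suppose that $x\sim_px'$ and $x\ne p$. Then $\xi_2$ lies strictly between $\xi_1$ and $\xi_3$. By monotonicity, $(y')^2$ lies between $y^1$ and $y^3$, so $y\sim_py'$.
\end{proof}

\section{Transfer Entropy}\label{sec:entropy}

All random variables take finitely many values. We use $H$ for entropy and $I$ for mutual information. One variable \emph{determines} another if the second is a function of the first. A \emph{process} is a sequence $A=(A_1,\dots,A_{n+1})$ of random variables in which $A_{t+1}$ determines $A_t$ for each $t$. For processes $A$ and $C$ and an interval $R\subseteq[n]$, define
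\[\tau_R(A,C)\;=\;\sum_{t\in R}I(A_t;C_{t+1}\mid C_t).\]
This measures the information that appears in $A$ before it appears in $C$. It is a sum of transfer entropies in the sense of Schreiber~\cite{Schreiber}, and is a form of Massey's directed information~\cite{Massey}. The facts about it in this section are consequences of the chain rule.

Each summand is non-negative and equals $H(A_t\mid C_t)-H(A_t\mid C_{t+1})$. Regrouping these terms for $R=[u,v]$ gives
\begin{equation}\label{eq:causal}
\tau_R(A,C)\;=\;\sum_{t=u}^{v}H(A_t\mid A_{t-1},C_t)\;-\;H(A_v\mid C_{v+1}),
\end{equation}
where $A_{u-1}$ is omitted from the term with $t=u$.

The first lemma is a triangle inequality.

\begin{lemma}\label{lem:triangle}
Let $A$, $C$ and $Z$ be processes, and let $R=[u,v]$. If $Z_{v+1}$ determines $A_{v+1}$ or determines $C_{v+1}$, then
\[\tau_R(A,C)\;\le\;\tau_R(A,Z)+\tau_R(Z,C).\]
\end{lemma}

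\begin{proof}
For each $t$, the chain rule gives
\begin{align*}
I(A_t;C_{t+1}\mid C_t)&\le I(Z_t;C_{t+1}\mid C_t)+I(A_t;C_{t+1}\mid C_t,Z_t),\\
I(A_t;C_{t+1}\mid C_t,Z_t)&=I(A_t;C_{t+1}\mid Z_t)-I(A_t;C_t\mid Z_t),\\
I(A_t;C_{t+1}\mid Z_t)&\le I(A_t;Z_{t+1}\mid Z_t)+I(A_{t+1};C_{t+1}\mid Z_{t+1}).
\end{align*}
Add these three lines and sum over $t\in R$. The terms $I(A_t;C_t\mid Z_t)$ telescope, leaving
\[\tau_R(A,C)\le\tau_R(A,Z)+\tau_R(Z,C)+I(A_{v+1};C_{v+1}\mid Z_{v+1})-I(A_u;C_u\mid Z_u).\]
The third term on the right is zero by hypothesis.
\end{proof}

\begin{lemma}\label{lem:colour}
Let $A$ and $C$ be processes, and let $c$ be a random variable with $I(A_t;C_{t+1}\mid C_t,c)=0$ for all $t\in R$. Then $\tau_R(A,C)\le H(c)$.
\end{lemma}

\begin{proof}
We have $I(A_t;C_{t+1}\mid C_t)\le I(c;C_{t+1}\mid C_t)=H(c\mid C_t)-H(c\mid C_{t+1})$, and the sum telescopes.
\end{proof}

\section{Delayed Tournaments}\label{sec:tournament}

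Fix an integer $h\ge1$, and let $n=49\cdot7^h$. For each $j\in[0,h]$, partition $[n]$ into consecutive intervals of length $7^j$, called the \emph{blocks} at \emph{level} $j$. There are $49$ blocks at level $h$. A block $B$ at a positive level is the union of seven blocks $B_1,\dots,B_7$ at the level below, listed from left to right and called its \emph{children}. For an integer $i$, let $B+i$ be the translate of $B$ by $i|B|$.

An \emph{outcome} $\sigma$ specifies a \emph{result} $\sigma_B\in[7]$ for every block $B$ at a positive level. It determines a \emph{winner} $S_B\in B$ for every block. The winner of a block at level $0$ is its only element, and otherwise $S_B=S_{B_i}$ where $i=\sigma_B$. The \emph{deadline} of a block at a positive level is
\[\delta(B)=\min\{n,\;\max B+6|B|\}.\]
Note that $\delta(B')\le\delta(B)$ whenever $B'\subseteq B$. For $t\in[n+1]$, let
\[x_t(\sigma)=\bigl(t,\;(\sigma_B:\delta(B)<t)\bigr).\]
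This is the record of the results announced before time $t$. The distinct records are the nodes of a rooted tree $T_h$, in which $x_t(\sigma)$ is the parent of $x_{t+1}(\sigma)$. The node $x_t(\sigma)$ has depth $t$, and the leaves $x_{n+1}(\sigma)$ correspond to the outcomes.

Define a graph $G_h$ over $T_h$ as follows. For every outcome $\sigma$ and every block $B$ at level $h$, join the leaf $x_{n+1}(\sigma)$ to $x_s(\sigma)$, where $s$ is the winner of $B$ under $\sigma$. Every edge joins a leaf to a non-leaf, so $G_h$ and its replications are bipartite.

\begin{lemma}\label{lem:tournament}
The width of $G_h$ over $T_h$ is at most $49(h+1)$.
\end{lemma}

\begin{proof}
Let $v=x_t(\sigma)$. Suppose that $s<t$ and that $x_s(\sigma)$ has a neighbour $x_{n+1}(\sigma')$ in $D(v)$. Then $s$ wins every block containing it under $\sigma'$. Also, $\sigma'$ agrees with $\sigma$ on all blocks with deadline less than $t$.

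If the level-$h$ block containing $s$ has deadline less than $t$, then $s$ is its winner under $\sigma$. This accounts for at most $49$ values of $s$. Otherwise, let $B$ be the smallest block at a positive level with $s\in B$ and $\delta(B)\ge t$. Then $s$ is the winner under $\sigma$ of a child of $B$. Since $\min B<t\le\delta(B)$, the block $B$ either contains $t$, or is one of the six blocks at its level just before the block containing $t$. There are $h$ choices for the level, at most seven for $B$, and seven for the child. This accounts for at most $49h$ further values.
\end{proof}

\section{Tree-Width and Queue Layouts}\label{sec:lower}

We now prove Theorem~\ref{thm:main}. Throughout this section, assume that $G_h$ has a $2q$-colouring of its edges and relations $\sim_p$ that satisfy (a)--(c) of Lemma~\ref{lem:classes}. The aim is to show that $\log(2q)\ge h/2$.

\subsection*{The cost of a block}

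Choose the results $\sigma_B$ independently and uniformly at random, and write $x_t=x_t(\sigma)$. Let
\[F_t=(\sigma_B:\max B<t)\]
list the results of the blocks that end before time $t$, whether or not they have been announced. Since $\delta(B)\ge\max B$, the variable $F_t$ determines $x_1,\dots,x_t$. For $t\le s\le n+1$, let
\[L(s,t)=\bigl(t,\;F_t,\;\text{the class of $x_s$ under }{\sim_{x_t}}\bigr).\]
For each block $B$ and each $t\in[n+1]$, define
\[Y_t=L(n+1,t),\qquad X^B_t=L\bigl(S_B,\min\{t,S_B\}\bigr),\qquad E^B_t=\min\{S_B,t+1\}.\]
So $Y$ follows the class of the leaf, $X^B$ follows the class of the node $x_{S_B}$ until that node is reached, and $E^B$ records only whether and when it has been reached. By Lemma~\ref{lem:classes}(b), $Y$ and $X^B$ are processes. Clearly $E^B$ is a process too. The definitions and Lemma~\ref{lem:classes}(a) give three further properties.
\begin{enumerate}
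\item[(P1)] $X^B_t$ determines $E^B_t$. Indeed, if the first coordinate of $X^B_t$ is $r$, then $S_B=r$ when the class is $\{x_r\}$, and $S_B>t$ otherwise.
\item[(P2)] If $t>\max B$, then $X^B_t=(S_B,F_{S_B},\{x_{S_B}\})$, and $F_t$ determines $X^B_t$ and $E^B_t$.
\item[(P3)] $Y_t$ determines $F_t$. If $t\le\min B$, then $X^B_t$ determines $F_t$.
\end{enumerate}
The \emph{cost} of $B$ on an interval $R$, relative to a process $Z$, is
\[\varphi_R(B,Z)=\tau_R(X^B,Z)+\tau_R(Z,X^B)+\tau_R(E^B,Z).\]
It is a sum over $t\in R$ of non-negative terms that do not depend on $R$. The edges of $G_h$ bound the cost at the top level.

\begin{lemma}\label{lem:top}
If $B$ is at level $h$, then $\varphi_R(B,Y)\le3\log(2q)$ for every interval $R\subseteq[n]$.
\end{lemma}

\begin{proof}
Let $c$ be the colour of the random edge $x_{S_B}x_{n+1}$, so $H(c)\le\log(2q)$. We check that Lemma~\ref{lem:colour} applies to each of the three terms of the cost. Consider two outcomes with the same value of $c$. Let $s$ and $s'$ be their values of $S_B$, and let $xy$ and $x'y'$ be their edges.

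Suppose that the outcomes have the same value of $Y_t$. Then they share $F_t$ and $x_1,\dots,x_t$. Let $r=\min\{t,s,s'\}$ and $p=x_r$. By Lemma~\ref{lem:classes}(b) we have $y\sim_py'$, and so $x\sim_px'$ by (c). If $r\in\{s,s'\}$, then $x=x'=p$ by (a). In every case $\min\{t,s\}=\min\{t,s'\}=r$, and the outcomes have the same value of $X^B_t$. Thus $(Y_t,c)$ determines $X^B_t$, and also $E^B_t$ by (P1). This deals with the first and third terms.

Suppose instead that the outcomes have the same value of $X^B_t$, and that $s>t$. Then they share $F_t$ and $p=x_t$, and we have $x\sim_px'$ and $x\ne p$. By Lemma~\ref{lem:classes}(c), they have the same value of $Y_t$. On the other hand, if $S_B\le t$ then $X^B_{t+1}=X^B_t$. So, given any value of $(X^B_t,c)$, one of $Y_t$ and $X^B_{t+1}$ is constant. This deals with the second term.
\end{proof}

\subsection*{One round}

In the next two lemmas, $B$ is a block at a positive level with children $B_1,\dots,B_7$, and $B'\subseteq[n]$ is one of the blocks $B+1,\dots,B+6$. The interval $R=[u,v]$ satisfies $1\le u\le\min B$ and $v=\max B$.

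The first lemma is the only place where the delay is exploited. The node of the winner of $B'$ does not depend on $\sigma_B$. Consequently, relative to that winner, $B$ costs more than its average child.

\begin{lemma}\label{lem:gain}
For $Z=X^{B'}$,
\[\varphi_R(B,Z)\;\ge\;\frac17\sum_{i=1}^7\varphi_R(B_i,Z)+\frac74.\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:independent}
\sigma_B\text{ is independent of }\bigl(Z_v,X^{B_1}_{v+1},\dots,X^{B_7}_{v+1}\bigr).
\end{equation}
Change $\sigma_B$ while keeping all the other results fixed. This does not alter $F_v$, $S_{B'}$ or any $S_{B_i}$. It does not alter $x_{S_{B'}}$ either, because $S_{B'}\le\max B'\le\delta(B)$. These variables determine the tuple in \eqref{eq:independent}, which proves the claim.

On the event $\sigma_B=i$ we have $X^B=X^{B_i}$ and $E^B=E^{B_i}$. Consider any conditional entropy that involves only $Z_1,\dots,Z_v$ and terms of $X^B$ and $E^B$ up to time $v+1$. By \eqref{eq:independent}, adding $\sigma_B$ to the conditioning turns it into the average over $i$ of the same entropy with $B_i$ in place of $B$. We apply this observation to the expansion \eqref{eq:causal} of each term of the cost.

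For $\tau_R(X^B,Z)$, the subtracted term $H(X^B_v\mid Z_{v+1})$ is zero by (P2) and (P3). The same is true for each child. Conditioning on $\sigma_B$ does not increase the other terms. Hence
\[\tau_R(X^B,Z)\ge\frac17\sum_i\tau_R(X^{B_i},Z).\]

For $\tau_R(Z,X^B)$, the subtracted term is $H(Z_v\mid X^B_{v+1})$. It is unchanged by conditioning on $\sigma_B$, since $X^B_{v+1}$ determines $S_B$ and hence $\sigma_B$. Again the other terms do not increase. Hence
\[\tau_R(Z,X^B)\ge\frac17\sum_i\tau_R(Z,X^{B_i}).\]

For $\tau_R(E^B,Z)$, the subtracted terms for $B$ and its children are again zero. This time we keep track of the decrease caused by conditioning:
\begin{equation}\label{eq:surplus}
\tau_R(E^B,Z)=\frac17\sum_i\tau_R(E^{B_i},Z)+\sum_{t=u}^vI(\sigma_B;E^B_t\mid E^B_{t-1},Z_t),
\end{equation}
where $E^B_{u-1}$ is the constant $u$. Let $t\in B_i$. Condition on a value of $Z_t$ and on $E^B_{t-1}=t$, which is the event $S_B\ge t$. Given $Z_t$ alone, $\sigma_B$ is uniform, and each of the $7-i$ results greater than $i$ implies $S_B\ge t$. So under our conditioning, the event $\sigma_B=i$ has probability at most $1/(8-i)$.

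The mutual information of $\sigma_B$ and $E^B_t$ is the expected relative entropy of the distribution of $\sigma_B$ after observing $E^B_t$, with respect to its distribution beforehand. This relative entropy is always non-negative. If we observe $E^B_t=t$, then $S_B=t$ and $\sigma_B=i$ with certainty, so it is at least $\log(8-i)$. Averaging over the conditioning gives
\[I(\sigma_B;E^B_t\mid E^B_{t-1},Z_t)\ge\Pr(S_B=t)\,\log(8-i).\]
Since $\Pr(S_B\in B_i)=\frac17$, the last sum in \eqref{eq:surplus} is at least $\frac17\log(7!)>\frac74$.
\end{proof}

The triangle inequality transfers this gain from $X^{B'}$ to $Y$. The loss in doing so is charged to $B'$.

\begin{lemma}\label{lem:round}
$\displaystyle\frac17\sum_{i=1}^7\varphi_R(B_i,Y)+\frac74\;\le\;\varphi_R(B,Y)+3\,\varphi_R(B',Y)$.
\end{lemma}

\begin{proof}
Let $Z=X^{B'}$. By (P3), both $Y_{v+1}$ and $Z_{v+1}$ determine $F_{v+1}$. By (P2), they therefore determine $X^C_{v+1}$ and $E^C_{v+1}$ for each $C\in\{B,B_1,\dots,B_7\}$. Applying Lemma~\ref{lem:triangle} to each term of the cost gives
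\begin{align*}
\varphi_R(B_i,Y)&\le\varphi_R(B_i,Z)+2\tau_R(Z,Y)+\tau_R(Y,Z),\\
\varphi_R(B,Z)&\le\varphi_R(B,Y)+2\tau_R(Y,Z)+\tau_R(Z,Y).
\end{align*}
Average the first inequality over $i$, apply Lemma~\ref{lem:gain}, and then apply the second inequality. The result follows because $\tau_R(Z,Y)+\tau_R(Y,Z)\le\varphi_R(B',Y)$.
\end{proof}

\subsection*{All rounds}

We arrange that the charges received by any one block are on disjoint intervals, so that they add up to at most a single cost.

\begin{lemma}\label{lem:sum}
$\log(2q)\ge h/2$.
\end{lemma}

\begin{proof}
For each block $B$, let
\[R(B)=\bigl((B-1)\cup B\bigr)\cap[n],\qquad W(B)=\bigl((B-7)\cup\dots\cup(B-1)\cup B\bigr)\cap[n],\]
and let $\Phi(B)=\varphi_{W(B)}(B,Y)$. Suppose that $B$ is at a positive level and that $B+6\subseteq[n]$. Each child satisfies $W(B_i)\subseteq R(B)$, since $7|B_i|=|B|$. Apply Lemma~\ref{lem:round} with $R=R(B)$, and average over $B'\in\{B+2,B+4,B+6\}$. This gives
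\begin{equation}\label{eq:step}
\frac17\sum_{i=1}^7\Phi(B_i)+\frac74\;\le\;\sum_{e\in\{0,2,4,6\}}\varphi_{R(B)}(B+e,Y).
\end{equation}

Let $a_j=42\cdot7^{h-j}+7$. There are $49\cdot7^{h-j}\ge a_j$ blocks at level $j$. Let $Q_j$ be $7^{j-h}$ times the sum of $\Phi$ over the first $a_j$ of them.

For $j\ge1$, sum \eqref{eq:step} over the first $a_j-6$ blocks at level $j$. Their children are exactly the first $7(a_j-6)=a_{j-1}$ blocks at level $j-1$. On the right, only the first $a_j$ blocks at level $j$ occur. Such a block $C$ occurs at most once with each of the intervals $R(C)$, $R(C-2)$, $R(C-4)$ and $R(C-6)$, and with no others. These are disjoint subsets of $W(C)$, so $C$ contributes at most $\Phi(C)$. After multiplying by $7^{j-h}$ we obtain
\[Q_j\;\ge\;Q_{j-1}+\frac74(a_j-6)\,7^{j-h}\;\ge\;Q_{j-1}+\frac{147}{2}.\]
Since $Q_0\ge0$, it follows that $Q_h\ge147h/2$. On the other hand $a_h=49$, so $Q_h\le147\log(2q)$ by Lemma~\ref{lem:top}.
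\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\le196$ then a single edge suffices. Otherwise let $h=\lfloor k/49\rfloor-1\ge3$, and let $q\ge1$ be the largest integer less than $2^{h/2-1}$. Let $N$ be given by Lemma~\ref{lem:classes} for $G_h$ and $q$, and let $G=G_h^{(N)}$. Then $G$ is bipartite, and $\tw(G)\le49(h+1)\le k$ by Lemmas~\ref{lem:width} and~\ref{lem:tournament}. If $\qn(G)\le q$, then Lemmas~\ref{lem:classes} and~\ref{lem:sum} give $q\ge2^{h/2-1}$, a contradiction. Hence $\qn(G)\ge2^{h/2-1}\ge2^{k/98-2}$.
\end{proof}

\section{Subdivisions and Stack Layouts}\label{sec:subdivisions}

The next lemma is a version of one due to Dujmovi\'c and Wood~\cite{DW}. We include the short proof.

\begin{lemma}\label{lem:subdivision}
If $G'$ is a subdivision of $G$ with at most $\ell$ division vertices per edge, then $\qn(G)\le(2\,\qn(G')+1)^{\ell+1}$.
\end{lemma}

\begin{proof}
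Order $V(G)$ as in an optimal queue layout of $G'$. For each edge of $G$, follow its path in $G'$ from its left end, and record the queue and the direction of each step. There are at most $(2\,\qn(G')+1)^{\ell+1}$ possible records. Two edges with four distinct ends have disjoint paths. If their records agree, then the path that starts on the left is still on the left after every step, as otherwise two edges in one queue of $G'$ would be nested. So edges with the same record are not nested.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
Let $G$ be the graph from Theorem~\ref{thm:main}. Ganley and Heath~\cite{GH} proved that every graph satisfies $\sn(G)\le\tw(G)+1$. Dujmovi\'c and Wood~\cite{DW} proved that every graph $G$ has a $3$-stack subdivision with $\Oh(\log\sn(G))$ division vertices per edge. So our graph has a $3$-stack subdivision $G'$ with $\Oh(\log k)$ division vertices per edge. Subdividing edges does not increase tree-width, and $\qn(G')\ge2^{\Omega(k/\log k)}$ by Lemma~\ref{lem:subdivision}.
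\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
For each $\ell\ge1$, take the graph from Theorem~\ref{thm:main} with $k=\ell^2$, and subdivide every edge exactly $\ell$ times. By Lemma~\ref{lem:subdivision}, the resulting graphs have unbounded queue-number. Let $M$ be an $r$-shallow minor of one of them.

Suppose that $\ell\ge4r+1$. Original vertices are at distance more than $4r+1$ from each other, so no two contracted subgraphs that contain original vertices are adjacent. Every other contracted subgraph is a path of division vertices, and has degree at most $2$ in $M$. Hence $|E(M)|\le2|V(M)|$. If instead $\ell\le4r$, then $\tw(M)\le16r^2$, and so $|E(M)|\le16r^2|V(M)|$.
\end{proof}

\section{Tree-Width and Track Layouts}\label{sec:tracks}

It remains to prove the upper bound in Theorem~\ref{thm:track}. We use the breadth-first partition of a $k$-tree from \cite{DMW}, and the vertex-ordering and queues of Wiechert~\cite{Wiechert}, with the queues named by binary words. The new point is that the words on the edges entering a vertex share long prefixes. This limits the number of combinations that can occur.

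Let $G$ be a connected $k$-tree with a fixed construction order. The \emph{parents} of a vertex $y$ are its earlier neighbours, and $K(y)$ is the clique formed by $y$ and its parents. The \emph{predecessors} of $y$ are $y$, its parents, their parents, and so on. Let $w(y)\le k+1$ be the maximum of $|K(z)|$ over the predecessors $z$ of $y$.

Let $r$ be the first vertex, and let the \emph{depth} of a vertex be its distance from $r$. Adding a vertex whose neighbourhood is a clique does not change any distance between earlier vertices. Hence every vertex at depth $d\ge1$ has a parent at depth $d-1$, and all its parents are at depth $d-1$ or $d$. In particular, $r$ is a predecessor of every vertex. A \emph{part} is a component of the subgraph induced by the vertices at one depth. For $k\ge1$, each part $P$ is a connected $(k-1)$-tree under the inherited construction order. A subscript $P$ indicates that a notion is evaluated within $P$.

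Let $y$ be in a part $P$ at depth $d\ge1$. A parent of $y$ outside $P$ is adjacent to each parent $x$ of $y$ inside $P$. It is a parent of $x$, since it has smaller depth. Repeating this argument shows that it is a parent of every predecessor of $y$ within $P$, including the first vertex of $P$. The parents of that first vertex form a clique in a single part $P'$ at depth $d-1$. Let $\pi(P)$ be the last of them in the construction order. Then all the parents of $y$ outside $P$ lie in $K_{P'}(\pi(P))$. If there are at least $a$ of them, then
\begin{equation}\label{eq:widths}
w_P(y)\le w(y)-\max\{a,1\}\qquad\text{and}\qquad w_{P'}(\pi(P))\le w(y)-1.
\end{equation}
The first inequality follows from the common parents just found. For the second, apply the first to $\pi(P)$, which is a predecessor of $y$; if $\pi(P)=r$, use $w(y)\ge2$ instead.

\begin{lemma}\label{lem:words}
Every connected $k$-tree $G$ has a vertex-ordering $<$, a map $\mu:V(G)\to\mathbb{Z}_3^k$, and a binary word $\lambda(x,y)$ for each vertex $y$ and each $x\in K(y)$, such that:
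\begin{enumerate}
\item[\textup{(a)}] if $\lambda(x,y)=\lambda(x',y')$ and $y\le y'$, then $x\le x'$;
\item[\textup{(b)}] if $x$ is a parent of $y$, then $\mu(y)-\mu(x)$ is non-zero and its first non-zero coordinate is $1$;
\item[\textup{(c)}] if $x_1,\dots,x_m$ are any distinct members of $K(y)$, listed in construction order, then $\lambda(x_1,y)$ has at most $w(y)-1$ letters, and for $i\ge2$ the word $\lambda(x_i,y)$ consists of a prefix of $\lambda(x_{i-1},y)$ followed by at most $w(y)-i+1$ letters.
\end{enumerate}
\end{lemma}

\begin{proof}
We always let $\lambda(y,y)$ be the empty word. This settles the case of a single vertex, and hence the case $k=0$. For $k\ge1$, apply induction to each part. Order the parts by depth. Order the parts $P$ at a given positive depth by the position of $\pi(P)$ in the previous depth, breaking ties arbitrarily. The vertices of each part appear consecutively, in the order given by induction.

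For $y$ in a part $P$ at depth $d$, let $\mu(y)=(d\bmod3,\mu_P(y))$. Then (b) holds. For a parent $x$ of $y$, let
\[\lambda(x,y)=\begin{cases}0\,\lambda_P(x,y)&\text{if }x\in P,\\ 1\,\lambda_{P'}(x,\pi(P))&\text{otherwise.}\end{cases}\]

For (a), let $y\in P$ and $y'\in Q$. The case of the empty word is trivial. Suppose that the common word starts with $0$. Then $x\in P$ and $x'\in Q$. If $P\ne Q$ then $x<x'$, and if $P=Q$ then induction applies. Now suppose that the word starts with $1$. Then $\pi(P)\le\pi(Q)$, and $x$ and $x'$ lie in the parts containing $\pi(P)$ and $\pi(Q)$, respectively. Again, either these parts differ and $x<x'$, or induction applies.

For (c), the condition is trivial for $x_i=y$, so assume that all the $x_i$ are parents of $y\in P$. Those outside $P$ come first; say there are $a$ of them. For $i\le a$, the condition follows from induction in $P'$ and the second inequality of \eqref{eq:widths}. For $i=a+1$, the whole word has at most $w_P(y)\le w(y)-\max\{a,1\}$ letters, which suffices. For $i\ge a+2$, induction in $P$ bounds the number of letters after the shared prefix by $w_P(y)-(i-a)+1\le w(y)-i+1$.
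\end{proof}

\begin{lemma}\label{lem:tracks}
If $k\ge1$ and $\tw(G)\le k$, then $\tn(G)\le3^k(k+1)^{2k+2}\,2^{k(k+5)/2}$.
\end{lemma}

\begin{proof}
We may assume that $G$ is a connected $k$-tree. Apply Lemma~\ref{lem:words}, and let $\chi$ be a proper $(k+1)$-colouring of $G$. If $y$ has parents $x_1,\dots,x_m$ in construction order, then its \emph{signature} consists of $\chi(y)$, $\mu(y)$ and the sequence of pairs $(\chi(x_i),\lambda(x_i,y))$. Use one track for each signature, ordered by $<$. Each track is an independent set.

Consider two edges between the same two tracks. By (b), their parent ends lie in the same track. So we may write them as $xy$ and $x'y'$, with parent ends $x$ and $x'$, where $\chi(x)=\chi(x')$ and the vertices $y$ and $y'$ have the same signature. The parents of a vertex have distinct colours, so $\lambda(x,y)=\lambda(x',y')$. By (a), the edges do not form an X-crossing.

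We count the signatures. There are at most $3^k(k+1)^2$ choices for $\mu(y)$, $\chi(y)$ and $m$. By (c), every word has at most $k$ letters. Given the earlier pairs, the $i$th pair is specified by one of $k+1$ colours, one of at most $k+1$ prefixes, and a suffix of at most $k+2-i$ letters. Hence the number of signatures is at most
\[3^k(k+1)^2\prod_{i=1}^k(k+1)^2\,2^{k+3-i}\;=\;3^k(k+1)^{2k+2}\,2^{k(k+5)/2}.\qedhere\]
\end{proof}

\section{Open Problems}\label{sec:open}

\begin{enumerate}
\item The base of the exponential growth of queue-number with tree-width lies between $2^{1/98}$ and $2$. Is there a constant $c<2$ such that every graph with tree-width $k$ has queue-number $\Oh(c^k)$?

\item Theorem~\ref{thm:track} does not determine the order of $\log t_k$, which lies between linear and quadratic. Pupyrev's question~\cite{Pupyrev} of whether $t_k\le2^{\Oh(k)}$ remains open.

\item Our graphs are very large, because of the use of Ramsey's theorem. What is the maximum queue-number of an $n$-vertex graph with a $3$-stack layout?

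\item Our lower bound for three-dimensional drawings concerns the cross-section only. Does every $n$-vertex graph with tree-width $k$ have a drawing with volume $k^{\Oh(1)}n$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BDHK} M.~A. Bekos, G.~Da~Lozzo, P.~Hlin\v{e}n\'y and M.~Kaufmann, \emph{Product structure meets track layouts}, arXiv:2608.27096, 2026.

\bibitem{DEHMW} V.~Dujmovi\'c, D.~Eppstein, R.~Hickingbotham, P.~Morin and D.~R. Wood, \emph{Stack-number is not bounded by queue-number}, Combinatorica, 42 (2022), pp.~151--164.

\bibitem{Planar} V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt and D.~R. Wood, \emph{Planar graphs have bounded queue-number}, J. ACM, 67 (2020), article~22.

\bibitem{DMW} V.~Dujmovi\'c, P.~Morin and D.~R. Wood, \emph{Layout of graphs with bounded tree-width}, SIAM J. Comput., 34 (2005), pp.~553--579; arXiv:cs/0406024.

\bibitem{DW} V.~Dujmovi\'c and D.~R. Wood, \emph{Stacks, queues and tracks: layouts of graph subdivisions}, Discrete Math. Theor. Comput. Sci., 7 (2005), pp.~155--202.

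\bibitem{GH} J.~L. Ganley and L.~S. Heath, \emph{The pagenumber of $k$-trees is $O(k)$}, Discrete Appl. Math., 109 (2001), pp.~215--221.

\bibitem{HLR} L.~S. Heath, F.~T. Leighton and A.~L. Rosenberg, \emph{Comparing queues and stacks as mechanisms for laying out graphs}, SIAM J. Discrete Math., 5 (1992), pp.~398--412.

\bibitem{HR} L.~S. Heath and A.~L. Rosenberg, \emph{Laying out graphs using queues}, SIAM J. Comput., 21 (1992), pp.~927--958.

\bibitem{Massey} J.~L. Massey, \emph{Causality, feedback and directed information}, in Proc. International Symposium on Information Theory and its Applications, 1990, pp.~303--305.

\bibitem{Pupyrev} S.~Pupyrev, \emph{Improved bounds for track numbers of planar graphs}, J. Graph Algorithms Appl., 24 (2020), pp.~323--341.

\bibitem{Schreiber} T.~Schreiber, \emph{Measuring information transfer}, Phys. Rev. Lett., 85 (2000), pp.~461--464.

\bibitem{Wiechert} V.~Wiechert, \emph{On the queue-number of graphs with bounded tree-width}, Electron. J. Combin., 24 (2017), paper P1.65.

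\end{thebibliography}
\end{document}
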